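\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Hol}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Pc}[1]{(\mathrm{P}_{#1})}
\newcommand{\Pall}{(\mathrm{P})}
\DeclareMathOperator{\Spec}{Spec}

\title{Metrizable spaces of real places}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M(K)$ be the space of $\R$-places of a field $K$. We solve the realization problem for these spaces in the metrizable case: a compact metrizable space $X$ is homeomorphic to some $M(K)$ if and only if, for every $m$, every map from a closed subset of $X$ to the sphere $S^m$ extends to $X$ once it is composed with the projection $S^m\to\RP^m$. The condition is necessary for every field. Consequently, the torus is not a space of $\R$-places, and a product of two such spaces is again one only if a factor is totally disconnected; on the other hand, every compact metrizable space of dimension $1$ is realizable. The last statement fails for a space of weight $\aleph_2$. We also prove the conjecture that $M(k(t_1,\ldots,t_n))$ has dimension $n$ when $k$ is totally Archimedean.
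\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be a formally real field. An \emph{$\R$-place} of $K$ is a place with values in $\R\cup\{\infty\}$. The set $M(K)$ of these places has a natural compact Hausdorff topology, introduced by Dubois \cite{dubois}, for which it is a quotient of the space of orderings of $K$. It is closely tied to the real holomorphy ring, to sums of even powers and to the real points of algebraic varieties \cite{becker,becker-gondard,lam,schulting}.

The topological spaces that occur as spaces of orderings are exactly the Boolean spaces \cite{craven}. The \emph{realization problem} asks which compact Hausdorff spaces are \emph{realizable}, that is, homeomorphic to some $M(K)$. Osiak showed that Boolean spaces are realizable \cite{osiak}. Efrat and Osiak showed that realizability passes to closed subspaces, to finite disjoint unions and to products with a Boolean space \cite{efrat-osiak}. Much of the remaining work concerns function fields \cite{bkk,brown-merzel}. In particular, if $k$ is totally Archimedean then $M(k(x,y))$ has covering dimension $2$ and cohomological dimension $1$ for $2$-divisible coefficients \cite{bkkmp,banakh-pot}. K.~Kuhlmann and F.-V.~Kuhlmann \cite[Section 1]{kk} single out two open questions: whether a product of realizable spaces is realizable and, as a test case, whether the torus is. They show that a natural injection of the torus in $M(\R(x,y))$ is not continuous. To our knowledge, no compact Hausdorff space had been shown to be non-realizable.

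In this paper we answer both questions, and we solve the realization problem for metrizable spaces. One step has a parallel in Spirito's study of the constructible topology of the Zariski space \cite{spirito}. There, a local question on the valuation rings containing a domain $D$ is moved to the finitely generated algebras $D[x_1,\ldots,x_n]$ \cite[Theorem 3.4]{spirito}. It is then decided by the fact, going back to Seidenberg \cite{seidenberg}, that adjoining a ratio which is undetermined at a point replaces that point by a whole line \cite[Proposition 5.1]{spirito}. For countable Noetherian local domains, this splitting of points suffices to determine the space up to homeomorphism \cite[Section 6]{spirito}. For $\R$-places, adjoining the ratios of $a_0,\ldots,a_m$ opens their common zeros into real projective space, whose topology is not totally disconnected. This leads to the following condition on a compact space $X$, for $m\geq1$:
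\begin{itemize}
\item[$\Pc{m}$] for every closed set $A\subseteq X$ and every continuous map $A\to S^m$, the composition $A\to S^m\to\RP^m$ extends continuously to $X$.
\end{itemize}
We say that $X$ has \emph{property $\Pall$} if it satisfies $\Pc{m}$ for every $m\geq1$.

In Section \ref{sect:general} we show that every $M(K)$ has property $\Pall$ (Theorem \ref{thm:necessary}). It follows that $M(K)$ never contains a product of two nondegenerate continua, and this settles the questions on the torus and on products (Corollaries \ref{cor:torus} and \ref{cor:products}).

The main work is the converse. In Section \ref{sect:bundles} we prove that $\Pall$, which is a statement on trivial vector bundles, implies the corresponding statement for all vector bundles (Theorem \ref{thm:bundles}). In Section \ref{sect:metr} we apply this to normal bundles in order to lift maps through blow-ups. We obtain that a compact metrizable space is realizable if and only if it has property $\Pall$, and that the field can then be chosen countable (Theorem \ref{thm:main}). In particular, all compact metrizable spaces of dimension $1$ are realizable (Corollary \ref{cor:lowdim}). Finitely many of the conditions $\Pc{m}$ are not enough in general (Example \ref{ex:finite}).

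The last two sections contain complements. Section \ref{sect:nonmetr} shows that metrizability cannot be dropped from Theorem \ref{thm:main}; we do not obtain a characterization of the non-metrizable realizable spaces. In Section \ref{sect:rational} we prove \cite[Conjecture 1.2]{bkkmp} on the dimension of $M(k(t_1,\ldots,t_n))$, which was established there for $n\leq2$.

\section{Notation and preliminaries}
Compact spaces are understood to be Hausdorff, and maps between topological spaces to be continuous. We write $I=[0,1]$, and we identify $\R\cup\{\infty\}$ with $\RP^1$.

\subsection{Dimension and cohomology}
We denote by $\dim$ the covering dimension and by $H^*$ \v{C}ech cohomology. We use the following standard facts on compact spaces \cite{dranishnikov,engelking}; a short proof of the third is in \cite[Section 4]{bkkmp}.
\begin{enumerate}[label=(D\arabic*)]
\item\label{D:ext} $\dim X\leq n$ if and only if every map from a closed subset of $X$ to $S^n$ extends to $X$. In this case the cohomology of $X$ vanishes in degrees above $n$.
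\item\label{D:lim} An inverse limit of compact spaces of dimension at most $n$ has dimension at most $n$. The cohomology of an inverse limit of compact spaces is the direct limit of their cohomologies.
\item\label{D:fib} If $X$ maps to a zero-dimensional compact space and all fibres have dimension at most $n$, then $\dim X\leq n$.
\end{enumerate}
For an abelian group $G$, the \emph{cohomological dimension} $\dim_GX$ is at most $n$ if and only if $H^{n+1}(X,A;G)=0$ for every closed $A\subseteq X$. A \emph{nondegenerate continuum} is a compact connected space with more than one point.

\subsection{Real places}\label{sect:places}
An $\R$-place of $K$ is a function $\xi\colon K\to\RP^1$ such that $\OO_\xi:=\xi^{-1}(\R)$ is a valuation ring of $K$, and $\xi$ restricts to a ring homomorphism $\OO_\xi\to\R$ whose kernel is the maximal ideal. The topology of $M(K)$ is the one induced by the product $(\RP^1)^K$, in which $M(K)$ is closed (see \cite[Section 1]{bkkmp}). Thus $M(K)$ is compact, and it is metrizable if $K$ is countable. It is nonempty exactly when $K$ is formally real. We always assume this, and realizable spaces are understood to be nonempty. If $k$ is a subfield of both $K$ and $\R$, we denote by $M_k(K)$ the closed subspace of the places that restrict to the inclusion on $k$.

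The \emph{real holomorphy ring} of $K$ is the $\Q$-algebra $\Hol(K):=\bigcap_{\xi\in M(K)}\OO_\xi$. Each $a\in\Hol(K)$ defines a map $\hat a\colon M(K)\to\R$, $\xi\mapsto\xi(a)$. It is classical that \emph{the functions $\hat a$ are uniformly dense in $C(M(K),\R)$}. Indeed, for $b\in K$ the elements $1/(1+b^2)$ and $b/(1+b^2)$ lie in $\Hol(K)$, and their values at $\xi$ determine $\xi(b)$. So the $\hat a$ separate points, and the Stone--Weierstrass theorem applies.

\subsection{Vector bundles}
Unless otherwise stated, vector bundles are real, have constant finite rank and carry a Euclidean metric. We write $\one^n$ for the trivial bundle of rank $n$, and $L^{-1}$ for the dual of a line bundle $L$. Over a compact base, the space $\Gamma(E)$ of sections of $E$ is given the supremum norm. If $e\in\Gamma(L)$ and $s\in\Gamma(E)$, we write $es$ for their product in $\Gamma(E\otimes L)$. A bundle is \emph{split} if it is a direct sum of line bundles; this includes the zero bundle.

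Over a compact space $X$, sections defined on a closed subset extend to $X$, every bundle is spanned by finitely many sections, and the two ends of a bundle on $X\times I$ are isomorphic \cite[Section 1.4]{atiyah}.

\subsection{Varieties}\label{sect:varieties}
Let $k$ be a subfield of $\R$. A \emph{variety} over $k$ is an integral separated $k$-scheme of finite type. If $V$ is smooth and projective of dimension $n$, the set $V(\R)$ of $k$-morphisms $\Spec\R\to V$ is a compact smooth $n$-manifold, possibly empty or disconnected.

We use Hironaka's theorem on the elimination of indeterminacy in the following form (\cite{hironaka}; see also \cite[Chapter 3]{kollar}). \emph{Given a rational map from a smooth projective $k$-variety $V$ to a projective $k$-variety, there is a finite composition $V'\to V$ of blow-ups along smooth closed subvarieties of positive codimension such that the map becomes a morphism on $V'$.} Each of these blow-ups is again smooth and projective.

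\section{General results}\label{sect:general}
We first restate property $\Pall$ as an approximation property. Note that $\Pall$, as well as each $\Pc{m}$, passes to closed subspaces.

Let $E$ be a bundle of positive rank on a compact space $X$. We call a section of $E$ \emph{principal} if it takes its values in a line subbundle $L\subseteq E$. Such a section can be written as
\begin{equation}\label{eq:factor}
s=es',\qquad e\in\Gamma(L),\quad s'\in\Gamma(E\otimes L^{-1})\text{ nowhere zero},
\end{equation}
where $s'$ is the inclusion of $L$ in $E$. A section without zeros is principal. We call a section \emph{almost principal} if it is a uniform limit of principal sections, and we call $E$ \emph{flexible} if all its sections are almost principal. The almost principal sections form a closed subset of $\Gamma(E)$. The restriction of a flexible bundle to a closed subspace is flexible, because sections extend.

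\begin{lemma}\label{lemma:extension}
Let $E$ be a bundle of positive rank on a compact space $X$, and let $s\in\Gamma(E)$. The following are equivalent:
\begin{enumerate}[(i)]
\item $s$ is almost principal;
\item for every closed set $A\subseteq X$ on which $s$ has no zeros, there is a line subbundle $L\subseteq E$ such that $s(x)\in L_x$ for all $x\in A$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) $\Longrightarrow$ (ii) Choose $c>0$ with $|s|\geq 2c$ on $A$, and a section $s'$ of a line subbundle $L'$ with $|s-s'|\leq c/2$ on $X$. Define an endomorphism $g$ of $E$ by
\[
g(v):=v+\frac{\langle v,s'\rangle}{\max\{|s'|^2,c^2\}}\,(s-s').
\]
Then $|g(v)-v|\leq|v|/2$, so $g$ is an automorphism. On $A$ we have $|s'|\geq c$, and hence $g(s')=s$. We can take $L:=g(L')$.

(ii) $\Longrightarrow$ (i) Given $\eta>0$, apply (ii) to $A=\{|s|\geq\eta\}$. The orthogonal projection of $s$ on $L$ is principal, and its distance from $s$ is at most $\eta$.
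\end{proof}

\begin{lemma}\label{lemma:basic}
Let $X$, $E$ and $s$ be as in the previous lemma.
\begin{enumerate}[(a)]
\item\label{basic:mult} If $s$ is almost principal and $e$ is a section of a line bundle, then $es$ is almost principal.
\item\label{basic:local} If $s$ is almost principal on a closed neighbourhood $B$ of its zero set, then it is almost principal on $X$.
\item\label{basic:P} $X$ satisfies $\Pc{m}$ if and only if $\one^{m+1}$ is flexible.
\end{enumerate}
\end{lemma}
\begin{proof}
\ref{basic:mult} Multiplication by $e$ is continuous and preserves principal sections.

\ref{basic:local} We check condition (ii) of Lemma \ref{lemma:extension}. We can enlarge $A$ so that it contains the complement of the interior of $B$. On $B$ there is a line subbundle containing $s$ over $A\cap B$. It glues with the line bundle spanned by $s$ on $A$, giving a line subbundle on $A\cup B=X$.

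\ref{basic:P} Line subbundles of $\one^{m+1}$ are the same as maps $X\to\RP^m$. By Tietze's theorem, the maps $A\to S^m$ are exactly those of the form $s/|s|$, where $s\in\Gamma(\one^{m+1})$ has no zeros on $A$. Now apply Lemma \ref{lemma:extension}.
\end{proof}

The necessary condition is obtained by covering $M(K)$ with the open sets defined by finitely generated algebras of ratios. For $m=1$, the mechanism is the one that lies behind the use of the functions $(x-a)/(y-b)$ in \cite{banakh-pot}.

\begin{theorem}\label{thm:necessary}
For every field $K$, the space $M(K)$ has property $\Pall$.
\end{theorem}
\begin{proof}
Let $a_0,\ldots,a_m\in\Hol(K)$, not all zero. For each $i$ with $a_i\neq0$, set
\[
U_i:=\{\xi\in M(K)\mid \Q[a_0/a_i,\ldots,a_m/a_i]\subseteq\OO_\xi\}.
\]
These sets are open. They cover $M(K)$, since $\xi\in U_i$ when $a_i$ has the least value among $a_0,\ldots,a_m$. On $U_i$ the vector
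\[
v_i(\xi):=\bigl(\xi(a_0/a_i),\ldots,\xi(a_m/a_i)\bigr)
\]
depends continuously on $\xi$, and its $i$-th coordinate is $1$. On $U_i\cap U_j$ we have $v_i(\xi)=\xi(a_j/a_i)v_j(\xi)$. Hence the $v_i$ span a line subbundle of $\one^{m+1}$. The section $(\hat a_0,\ldots,\hat a_m)$ equals $\hat a_iv_i$ on $U_i$, so it is principal.

By Section \ref{sect:places}, sections of this form are dense in $\Gamma(\one^{m+1})$. We conclude by Lemma \ref{lemma:basic}\ref{basic:P}.
\end{proof}

\begin{corollary}\label{cor:torus}
Let $X$ and $Y$ be nondegenerate continua. Then $X\times Y$ does not embed in $M(K)$, for any field $K$. In particular, no space containing a two-dimensional disk is realizable; this applies to the torus and to every compact manifold of dimension at least $2$.
\end{corollary}
\begin{proof}
It is enough to show that $X\times Y$ does not satisfy $\Pc{1}$. We use rational coefficients. Choose surjective maps $f\colon X\to I$ and $g\colon Y\to I$, and let $A:=f^{-1}(\partial I)$. The class of $f|_A$ in $H^0(A)$ is not constant, so it does not come from the connected space $X$. Its coboundary is therefore nonzero; that is, $f^*\colon H^1(I,\partial I)\to H^1(X,A)$ is injective. The same holds for $g$.

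Let $C:=(f\times g)^{-1}(\partial I^2)$. By the K\"unneth formula for compact pairs, the map $H^2(I^2,\partial I^2)\to H^2(X\times Y,C)$ is injective. Let $u\colon C\to\partial I^2\simeq S^1$ be the restriction of $f\times g$, and let $\theta$ generate $H^1(S^1)$. We have shown that the coboundary of $u^*\theta$ is nonzero, so $u^*\theta$ does not extend to $X\times Y$. Since $\theta$ is the pullback of a rational class on $\RP^1$, the composition of $u$ with $S^1\to\RP^1$ does not extend either.
\end{proof}

\begin{corollary}\label{cor:products}
Let $X$ and $Y$ be realizable. Then $X\times Y$ is realizable if and only if $X$ or $Y$ is totally disconnected.
\end{corollary}
\begin{proof}
If neither space is totally disconnected, both contain a nondegenerate continuum, and Corollary \ref{cor:torus} applies. Conversely, the product of a realizable space with a Boolean space is realizable by \cite{efrat-osiak}.
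\end{proof}

The realizability of closed subspaces is also due to Efrat and Osiak \cite{efrat-osiak}. We include a proof because we need to control the cardinality of the field.

\begin{proposition}\label{prop:closed}
Let $Y\subseteq M(K)$ be closed and nonempty. Then there is an algebraic extension $L$ of $K$ such that $M(L)\simeq Y$.
\end{proposition}
\begin{proof}
Consider the pairs $(L,\sigma)$, where $L$ is an extension of $K$ inside a fixed algebraic closure and $\sigma\colon Y\to M(L)$ is a map such that $\sigma(\xi)|_K=\xi$ for all $\xi\in Y$. Order them by extension. The union of a chain is again such a pair, since continuity can be checked on one element of the field at a time. Let $(L,\sigma)$ be maximal. As $\sigma$ is injective, we only need to show that it is surjective.

Suppose that $\zeta\in M(L)\setminus\sigma(Y)$. By density, there is an $a\in\Hol(L)$ with $\hat a>0$ on $\sigma(Y)$ and $\zeta(a)<0$. In particular, $a$ is not a square in $L$. Let $L':=L(\sqrt a)$.

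If $\xi\in\sigma(Y)$, then $4a$ is a unit of $\OO_\xi$, so $\OO_\xi[\sqrt a]$ is the integral closure of $\OO_\xi$ in $L'$. The extensions of $\OO_\xi$ to $L'$ are the localizations of this ring at its maximal ideals. Hence the $\R$-places of $L'$ extending $\xi$ correspond to the homomorphisms $\OO_\xi[\sqrt a]\to\R$ extending $\xi$, and exactly one of them takes a nonnegative value on $\sqrt a$.

It follows that the set of those $\xi'\in M(L')$ for which $\xi'|_L\in\sigma(Y)$ and $\xi'(\sqrt a)\in[0,\infty]$ is a compact set that restricts bijectively onto $\sigma(Y)$. The inverse bijection is continuous, and it extends $\sigma$ to $L'$. This contradicts maximality.
\end{proof}

\section{Vector bundles}\label{sect:bundles}
The aim of this section is to pass from trivial bundles to arbitrary ones. We first allow a twist by a line bundle, then sums of line bundles, and finally we show that there are no other bundles. Throughout the section, $X$ is a compact space with property $\Pall$, not necessarily metrizable.

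\begin{lemma}\label{lemma:twist}
Let $E$ be a bundle of positive rank on $X$ such that $E\oplus\one^i$ is flexible for every $i\geq0$. Then $E\otimes N$ is flexible for every line bundle $N$. In particular, $\one^n\otimes N$ is flexible for every $n\geq1$.
\end{lemma}
\begin{proof}
We claim that, if $F$ is flexible and a section $(\sigma,t)$ of $(F\otimes N)\oplus N$ is almost principal, then $\sigma$ is almost principal. By passing to the limit, we can assume that $(\sigma,t)$ is principal. By \eqref{eq:factor} we have $(\sigma,t)=e(\sigma',t')$, where $(\sigma',t')$ is a nowhere zero section of $(F\otimes N')\oplus N'$ for some line bundle $N'$. The zero set of $\sigma'$ has a closed neighbourhood $B$ on which $t'$ does not vanish. On $B$ the bundle $N'$ is trivial, so $F\otimes N'\simeq F$ is flexible there. By Lemma \ref{lemma:basic}\ref{basic:local} $\sigma'$ is almost principal, and by Lemma \ref{lemma:basic}\ref{basic:mult} so is $\sigma=e\sigma'$. This proves the claim.

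Now let $s\in\Gamma(E\otimes N)$, and choose $t_1,\ldots,t_k\in\Gamma(N)$ without common zeros. The section $(s,t_1,\ldots,t_k)$ has no zeros, so it is principal. Applying the claim with $F=E\oplus\one^{k-1},\ldots,E\oplus\one,E$, we remove $t_k,\ldots,t_1$ one at a time and find that $s$ is almost principal. The last statement follows from Lemma \ref{lemma:basic}\ref{basic:P}.
\end{proof}

\begin{lemma}\label{lemma:twolines}
Let $T$ and $N$ be line bundles on $X$, and let $j\geq0$. Then $(\one^j\oplus T)\otimes N$ is flexible. In particular, every sum of two line bundles is flexible.
\end{lemma}
\begin{proof}
Choose $t_1,\ldots,t_k\in\Gamma(T)$ without common zeros. We argue by induction on $k$, for all $X$, $T$, $N$ and $j$ at once. At each step, by Lemma \ref{lemma:twist}, it is enough to prove that $\one^j\oplus T$ is flexible for every $j$. If $k=1$ then $T$ is trivial, and this follows from $\Pall$.

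Let $k>1$, and let $(x,y)$ be a section of $\one^j\oplus T$. By Lemma \ref{lemma:twist}, the section $(y,t_k)$ of $\one^2\otimes T$ is almost principal. A small perturbation of $t_k$ does not create common zeros with $t_1,\ldots,t_{k-1}$, and almost principal sections form a closed set. So we can assume that $(y,t_k)$ is principal. Write
\[
y=ey',\qquad t_k=et',
\]
where $e$ is a section of a line bundle $L$, and $y',t'\in\Gamma(T\otimes L^{-1})$ have no common zeros.

On a closed neighbourhood of the zero set of $(x,y')$, the section $t'$ trivializes $T\otimes L^{-1}$. By $\Pall$ and Lemma \ref{lemma:basic}\ref{basic:local}, $(x,y')$ is a limit of principal sections $(x_1,y_1)$ of $\one^j\oplus(T\otimes L^{-1})$. The corresponding sections $(x_1,ey_1)$ converge to $(x,y)$, so it suffices to show that each of them is almost principal.

Write $(x_1,y_1)=f(x_2,y_2)$, where $f$ is a section of a line bundle $L'$ and $(x_2,y_2)$ has no zeros. Then
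\[
(x_1,ey_1)=f(x_2,ey_2),\qquad (x_2,ey_2)\in\Gamma\bigl((\one^j\oplus T)\otimes L'^{-1}\bigr).
\]
At a zero of $(x_2,ey_2)$ we have $y_2\neq0$, hence $e=0$, and hence $t_k=0$. So the zero set of $(x_2,ey_2)$ has a closed neighbourhood $B$ on which $t_1,\ldots,t_{k-1}$ have no common zeros. By the inductive hypothesis, $(\one^j\oplus T)\otimes L'^{-1}$ is flexible on $B$. Parts \ref{basic:local} and \ref{basic:mult} of Lemma \ref{lemma:basic} now show that $(x_1,ey_1)$ is almost principal.

For the last statement, note that $L_1\oplus L_2\simeq\bigl(\one\oplus(L_2\otimes L_1^{-1})\bigr)\otimes L_1$.
\end{proof}

\begin{lemma}\label{lemma:split}
Let $E=L_1\oplus\cdots\oplus L_n$ be a sum of $n\geq1$ line bundles on $X$. Then:
\begin{enumerate}[(a)]
\item\label{split:flex} $E$ is flexible;
\item\label{split:quot} $E/L$ is split for every line subbundle $L\subseteq E$.
\end{enumerate}
\end{lemma}
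\begin{proof}
Both statements are clear for $n=1$, and we proceed by induction.

\ref{split:flex} Let $(s_1,\ldots,s_n)\in\Gamma(E)$. By Lemma \ref{lemma:twolines}, after an arbitrarily small perturbation $(s_1,s_2)$ takes values in a line subbundle $N\subseteq L_1\oplus L_2$. The perturbed section lies in $N\oplus L_3\oplus\cdots\oplus L_n$, which is flexible by induction.

\ref{split:quot} The inclusion $\iota=(\iota_1,\ldots,\iota_n)\colon L\to E$ is a nowhere zero section of $E\otimes L^{-1}$. Applying Lemma \ref{lemma:twolines} to $(\iota_1,\iota_2)$, we find a line subbundle $N\subseteq L_1\oplus L_2$ and a bundle map
\[
\iota'\colon L\to E':=N\oplus L_3\oplus\cdots\oplus L_n
\]
so close to $\iota$ that $(1-\lambda)\iota+\lambda\iota'$ is injective on all fibres for every $\lambda\in I$. The cokernels of these maps form a bundle on $X\times I$. Hence
\[
E/L\simeq E/\iota'(L)\simeq (E/E')\oplus\bigl(E'/\iota'(L)\bigr).
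\]
The first summand is a line bundle, and the second is split by induction.
\end{proof}

The next result is a topological counterpart of the fact that finitely generated projective modules over a Pr\"ufer domain, such as $\Hol(K)$, are sums of invertible ideals.

\begin{theorem}\label{thm:bundles}
Let $X$ be a compact space with property $\Pall$. Then every vector bundle of positive rank on $X$ is split and flexible.
\end{theorem}
\begin{proof}
By Lemma \ref{lemma:split}\ref{split:flex}, it is enough to show that every bundle is split. A bundle is trivial on the members of some finite closed cover of $X$. So it suffices to prove the following: if $Y_1,Y_2\subseteq X$ are closed, and a bundle $E$ on $Y_1\cup Y_2$ is trivial on $Y_1$ and split on $Y_2$, then $E$ is split.

We use induction on the rank, the case of rank $0$ being trivial. Let $s$ be a section of $E$ that extends the first vector of a frame on $Y_1$. The bundle $E|_{Y_2}$ is flexible, so by Lemma \ref{lemma:extension} it has a line subbundle containing $s$ over $Y_1\cap Y_2$. Gluing it with the span of $s$ on $Y_1$, we obtain a line subbundle $L\subseteq E$. The quotient $E/L$ is trivial on $Y_1$, and it is split on $Y_2$ by Lemma \ref{lemma:split}\ref{split:quot}. By induction $E/L$ is split, and thus so is $E\simeq L\oplus E/L$.
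\end{proof}

For $\Z[1/2]$-coefficients, this extends to all fields the upper bound on cohomological dimension found in \cite{bkkmp} for $k(x,y)$.

\begin{corollary}\label{cor:H2}
Let $X$ be a compact space with property $\Pall$; for example, let $X=M(K)$ for any field $K$. Then $2\cdot H^2(X,A;\Z)=0$ for every closed $A\subseteq X$. In particular, $\dim_{\Z[1/2]}X\leq1$.
\end{corollary}
\begin{proof}
The group $H^2(X,A;\Z)$ classifies the Hermitian line bundles $E$ on $X$ equipped with a unit section $s$ over $A$, the sum corresponding to the tensor product. By Theorem \ref{thm:bundles} and Lemma \ref{lemma:extension}, $E$ has a real line subbundle $L$ containing $s$ over $A$. If $\pm v$ are the unit vectors of $L_x$, then $v\otimes v$ does not depend on the sign. This defines a unit section of $E\otimes_{\mathbb C}E$ that extends $s\otimes s$, so twice the class of $(E,s)$ is zero. Finally, $H^2(X,A;\Z[1/2])=H^2(X,A;\Z)\otimes\Z[1/2]=0$.
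\end{proof}

\section{The metrizable case}\label{sect:metr}
We now construct fields. The Zariski space of a function field is the inverse limit of its projective models \cite[Chapter VI, \S17]{zs}. We need the real form of this description, versions of which are well known (compare \cite{becker,schulting} and the graphoids of \cite{bkkmp}).

\begin{lemma}\label{lemma:limit}
Let $k$ be a subfield of $\R$, and let $(V_\lambda)$ be a directed inverse system of projective $k$-varieties with dominant transition morphisms. Let $F$ be the union of their function fields, and suppose that every $f\in F$ defines a morphism $V_\lambda\to\PP^1$ for some $\lambda$. Then $\varprojlim V_\lambda(\R)\simeq M_k(F)$.
\end{lemma}
\begin{proof}
For $p=(p_\lambda)$ in the limit and $f\in F$, set $\xi_p(f):=f(p_\lambda)\in\RP^1$, where $\lambda$ is large. Let $\OO_\lambda$ be the local ring of $V_\lambda$ at the image of $p_\lambda$. The union $\OO$ of the $\OO_\lambda$ is a local ring, and the points $p_\lambda$ define a $k$-homomorphism $\OO\to\R$ whose kernel is the maximal ideal. By hypothesis, $\OO$ contains $f$ or $f^{-1}$ for every nonzero $f\in F$. So $\OO$ is a valuation ring of $F$, and $\xi_p$ is the corresponding place. The map $p\mapsto\xi_p$ is continuous, because each coordinate $p\mapsto f(p_\lambda)$ is.

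Conversely, let $\xi\in M_k(F)$. By the valuative criterion of properness, the generic point $\Spec F\to V_\lambda$ extends uniquely to $\Spec\OO_\xi$. Composing with $\xi$ gives compatible points $p_\lambda\in V_\lambda(\R)$, and $f(p_\lambda)=\xi(f)$ whenever $f$ is a morphism on $V_\lambda$. By uniqueness, this construction applied to $\xi_p$ gives back $p$. Hence $p\mapsto\xi_p$ is a continuous bijection between compact spaces.
\end{proof}

The following lifting property is the reason why nontrivial bundles had to be considered.

\begin{lemma}\label{lemma:lift}
Let $X$ be a compact space with property $\Pall$. Let $V$ be a smooth projective $\Q$-variety, and let $\pi\colon V'\to V$ be the blow-up along a smooth closed subvariety $Z$ of codimension $r\geq1$. Then every map $\phi\colon X\to V(\R)$ is a uniform limit of maps of the form $\pi\circ\psi$, with $\psi\colon X\to V'(\R)$.
\end{lemma}
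\begin{proof}
The map $\pi$ is a homeomorphism over $V(\R)\setminus Z(\R)$, so we can assume that $Z(\R)\neq\emptyset$. Then $Z(\R)$ is a compact submanifold of codimension $r$. Choose a tubular neighbourhood, that is, a smooth bundle $N$ of rank $r$ on $Z(\R)$ and a diffeomorphism $\tau$ of $N$ onto an open subset of $V(\R)$ which is the identity on the zero section. Let $\widetilde N$ be the space of pairs $(\ell,v)$, where $\ell$ is a line through the origin in a fibre of $N$ and $v\in\ell$.

We first recall why the map $(\ell,v)\mapsto\pi^{-1}(\tau(v))$, defined for $v\neq0$, extends to a map $\tilde\tau\colon\widetilde N\to V'(\R)$ with $\pi(\tilde\tau(\ell,v))=\tau(v)$. Since the set $\{v\neq0\}$ is dense, the question is local near a point $z\in Z(\R)$. On a Zariski neighbourhood $U$ of $z$, the ideal of $Z$ is generated by functions $g=(g_1,\ldots,g_r)$ with independent differentials, and
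\[
\pi^{-1}(U(\R))=\{(p,\lambda)\in U(\R)\times\RP^{r-1}\mid g(p)\in\lambda\}.
\]
For $v\in N$ near $z$, let $G(v)$ be the average, over the segment from $0$ to $v$, of the derivative of $g\circ\tau$ along the fibre. It is a linear map from the fibre of $v$ to $\R^r$. It depends continuously on $v$, it is invertible for $v$ near $z$, and $g(\tau(v))=G(v)v$. Hence $(\ell,v)\mapsto(\tau(v),G(v)\ell)$ is the required extension.

Now let $B:=\phi^{-1}(\tau\{|v|\leq1\})$, a closed subset of $X$. We regard $\tau^{-1}\circ\phi|_B$ as a section $s$ of the pullback $E$ of $N$ along the induced map $B\to Z(\R)$. Fix $0<\eta<1$. By Theorem \ref{thm:bundles} and Lemma \ref{lemma:extension}, there is a line subbundle $L\subseteq E$ containing $s$ over $\{|s|\geq\eta\}$. Let $s'$ be the orthogonal projection of $s$ on $L$, and set
\[
\psi(x):=\begin{cases}
\tilde\tau(L_x,s'(x)) & \text{if }x\in B,\\
\pi^{-1}(\phi(x)) & \text{if }\phi(x)\notin\tau\{|v|<\eta\}.
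\end{cases}
\]
The two formulas are defined on closed sets that cover $X$, and they agree on the intersection, where $s'=s$. So $\psi$ is continuous. If $\pi(\psi(x))\neq\phi(x)$, then both points lie in the image under $\tau$ of the $\eta$-ball of one fibre of $N$. The diameters of these images tend uniformly to $0$ with $\eta$.
\end{proof}

We can now prove the main result. As in the classical embedding theorems of dimension theory, the embedding is the limit of a sequence of smaller and smaller perturbations.

\begin{theorem}\label{thm:main}
Let $X$ be a nonempty compact metrizable space, and let $F:=\Q(t_1,t_2,\ldots)$ be the rational function field in countably many indeterminates. The following are equivalent:
\begin{enumerate}[(i)]
\item\label{main:real} $X\simeq M(K)$ for some field $K$;
\item\label{main:P} $X$ has property $\Pall$;
\item\label{main:emb} $X$ embeds in $M(F)$;
\item\label{main:count} $X\simeq M(K)$ for some countable field $K$.
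\end{enumerate}
\end{theorem}
\begin{proof}
\ref{main:real} $\Longrightarrow$ \ref{main:P} is Theorem \ref{thm:necessary}, \ref{main:emb} $\Longrightarrow$ \ref{main:count} follows from Proposition \ref{prop:closed}, and \ref{main:count} $\Longrightarrow$ \ref{main:real} is trivial.

\ref{main:P} $\Longrightarrow$ \ref{main:emb} List the elements of $F$, with repetitions allowed, as $f_1,f_2,\ldots$, in such a way that $f_j\in\Q(t_1,\ldots,t_j)$. Let $V_0:=\Spec\Q$. Given $V_{j-1}$, let $t_j$ be the coordinate on the second factor of $V_{j-1}\times\PP^1$. By Hironaka's theorem there is a finite composition of blow-ups with smooth centres
\[
V_j\longrightarrow V_{j-1}\times\PP^1
\]
such that $f_j$ is a morphism $V_j\to\PP^1$. By Lemma \ref{lemma:limit}, $\varprojlim V_j(\R)\simeq M_\Q(F)=M(F)$.

For $i\leq j$, let $p_{ij}\colon V_j(\R)\to V_i(\R)$ be the projection. Fix a compatible metric on each $V_i(\R)$, and let $d_i$ be the corresponding uniform distance between maps $X\to V_i(\R)$. Since $X$ has a countable basis, there are maps $g_1,g_2,\ldots\colon X\to I$ such that, whenever $x\neq y$, we have $|g_i(x)-g_i(y)|=1$ for some $i$.

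We construct maps $\phi_j\colon X\to V_j(\R)$, starting from the constant map $\phi_0$, such that:
\begin{enumerate}[(a)]
\item $d_i(p_{ij}\circ\phi_j,\ p_{i,j-1}\circ\phi_{j-1})<2^{-j}$ for $i<j$;
\item for $1\leq i\leq j$, the map $t_i\circ p_{ij}\circ\phi_j$ is real-valued and differs from $g_i$ by less than $1/3$ at every point.
\end{enumerate}
Suppose that $\phi_{j-1}$ is given. Conditions (a) and (b) depend only on the composition of $\phi_j$ with $V_j(\R)\to V_{j-1}(\R)\times\RP^1$. As conditions on this composition, they are open in the uniform topology, and they are satisfied by the map $(\phi_{j-1},g_j)$. Apply Lemma \ref{lemma:lift} to each blow-up in turn, and use the uniform continuity of the maps between them. We find that $(\phi_{j-1},g_j)$ is a uniform limit of maps that factor through $V_j(\R)$. Hence $\phi_j$ exists.

By (a), for each $i$ the maps $p_{ij}\circ\phi_j$ converge uniformly, as $j\to\infty$, to a map $\psi_i\colon X\to V_i(\R)$. The $\psi_i$ are compatible with the projections, so they define a map $\psi\colon X\to\varprojlim V_i(\R)$. By (b), $|t_i\circ\psi_i-g_i|\leq1/3$ for every $i\geq1$. By the choice of the $g_i$, the map $\psi$ is injective, and since $X$ is compact it is an embedding.
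\end{proof}

Thus the spaces of $\R$-places of countable formally real fields are exactly the nonempty compact metrizable spaces with property $\Pall$, and $M(\Q(t_1,t_2,\ldots))$ is universal among them.

\section{Finite dimension}\label{sect:findim}
By \ref{D:ext}, the condition $\Pc{m}$ holds automatically when $m\geq\dim X$. In finite dimension, Theorem \ref{thm:main} therefore takes a simpler form.

\begin{corollary}\label{cor:lowdim}
Let $X$ be a nonempty compact metrizable space.
\begin{enumerate}[(a)]
\item If $\dim X\leq n$, then $X$ is realizable if and only if it satisfies $\Pc{m}$ for $1\leq m<n$.
\item If $\dim X\leq1$, then $X$ is realizable.
\item If $\dim X=2$, then $X$ is realizable if and only if, for every closed $A\subseteq X$ and every map $u\colon A\to S^1\subseteq\mathbb C$, the map $u^2$ extends to a map $X\to S^1$.
\item If $X$ is a polyhedron or a subspace of $\R^3$, then $X$ is realizable if and only if $\dim X\leq1$.
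\end{enumerate}
\end{corollary}
\begin{proof}
Part (a) follows from Theorem \ref{thm:main} and \ref{D:ext}. Parts (b) and (c) are special cases of it, since $S^1\to\RP^1$ can be identified with the squaring map.

For (d), a polyhedron of dimension at least $2$ contains a disk, and Corollary \ref{cor:torus} applies. For a compact subset of $\R^3$, it is classical that $\dim_GX=\dim X$ for every nonzero group $G$ (see \cite{dranishnikov}), and Corollary \ref{cor:H2} applies. The converse is (b).
\end{proof}

For instance, the Menger curve, the Sierpi\'nski carpet, the solenoids and the pseudo-arc are spaces of $\R$-places of countable fields.

Without a bound on the dimension, infinitely many of the conditions $\Pc{m}$ are needed. The next example is modelled on the construction of the Pontryagin surfaces (see \cite{dranishnikov}).

\begin{example}\label{ex:finite}
Fix $m\geq1$, and let $q\geq m+2$ be a power of $2$. We construct a compact metrizable space of dimension $q$ that satisfies $\Pc{1},\ldots,\Pc{m}$ and is not realizable. Cohomology is taken with coefficients in $\Z/2$.

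Let $N$ be a closed connected smooth $q$-manifold, let $2\leq r\leq m+1$, and let $g\colon N\to\R^r$ be a smooth map having $0$ as a regular value. Set $Z:=g^{-1}(0)$ and
\[
N_g:=\{(p,\lambda)\in N\times\RP^{r-1}\mid g(p)\in\lambda\}.
\]
Then $N_g$ is a closed connected $q$-manifold, the projection $N_g\to N$ has degree $1$ modulo $2$, and the pullback of $g$ to $N_g$ is principal.

We claim that, if $x^q=0$ for all $x\in H^1(N)$, then the same holds in $N_g$. Let $D:=Z\times\RP^{r-1}$, a hypersurface of $N_g$ with complement $N\setminus Z$. The map $\pi_1(N\setminus Z)\to\pi_1(N)$ is bijective if $r\geq3$. If $r=2$, it is surjective, and its kernel is normally generated by the meridians of $Z$, which bound M\"obius bands in $N_g$. In both cases, a class in $H^1(N_g)$ agrees outside $D$ with a class coming from $N$. By the Thom isomorphism, the difference is a sum of classes dual to components of $D$. The $q$-th power of such a class is the image of $w^{q-1}$ under the Gysin map, where $w$ is the first Stiefel--Whitney class of the normal bundle of the component. Since $w$ comes from $\RP^{r-1}$ and $q-1\geq r$, this power is zero. The claim follows because $x\mapsto x^q$ is additive.

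Now let $N_0:=S^q$ and $N_{j+1}:=(N_j)_{g_j}$, where the $g_j$ are chosen as follows. Once $N_i$ is constructed, fix a countable dense set of maps $N_i\to\R^r$ for each $r=2,\ldots,m+1$. By a diagonal enumeration, we arrange that each of these maps is treated at infinitely many steps $j\geq i$. At such a step, we use Sard's theorem to choose $g_j$ within $2^{-j}$ of its pullback to $N_j$. Let $X:=\varprojlim N_j$. The maps $X\to\R^r$ that factor through some $N_i$ are dense, so $\one^r$ is flexible on $X$ for $2\leq r\leq m+1$. Thus $X$ satisfies $\Pc{1},\ldots,\Pc{m}$.

By \ref{D:lim}, we have $x^q=0$ for every $x\in H^1(X)$, while the projection $\phi\colon X\to S^q$ is injective on $H^q$; in particular, $\dim X=q$. The sphere $S^q$ is the real locus of a smooth projective quadric over $\Q$, whose blow-up at a rational point has real locus $\RP^q$. If $X$ had property $\Pall$, then by Lemma \ref{lemma:lift} $\phi$ would be homotopic to a map factoring through $\RP^q$. Since $H^q(\RP^q)$ is generated by the $q$-th power of a class of degree $1$, the map $\phi$ would be zero on $H^q$, a contradiction. Hence $X$ is not realizable.
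\end{example}

\section{When $X$ is not metrizable}\label{sect:nonmetr}
The proof of Theorem \ref{thm:main} deals with one rational function at a time, and it perturbs all the coordinates at each step. For large spaces there is a further obstruction, which already appears in dimension $1$. The proof below uses a free set argument in the style of Kuratowski and Sierpi\'nski.

\begin{theorem}\label{thm:nonmetr}
There is a compact space of dimension $1$ and weight $\aleph_2$ that is not realizable. In particular, property $\Pall$ does not imply realizability for arbitrary compact spaces.
\end{theorem}
\begin{proof}
Let $C$ be the Cantor set, and let $(h_1,h_2)\colon C\to I^2$ be a surjective map. Let $\Lambda_1$ and $\Lambda_2$ be disjoint discrete sets of cardinalities $\aleph_1$ and $\aleph_2$, and let $\Lambda$ be their union. Let $\Omega:=(\Lambda_1\times\Lambda_2\times C)\cup\{*\}$ be the one-point compactification; it is zero-dimensional. Define $X\subseteq\Omega\times I^\Lambda$ as the set consisting of:
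\begin{itemize}
\item the points $(*,y)$ such that $y$ has at most one nonzero coordinate;
\item the points $((\alpha,\beta,c),y)$ such that $y_\gamma=0$ for $\gamma\notin\{\alpha,\beta\}$, and such that $y_\alpha=h_1(c)$ or $y_\beta=h_2(c)$.
\end{itemize}
The part of $X$ over $\Omega\setminus\{*\}$ is closed in $(\Omega\setminus\{*\})\times I^\Lambda$. For $\gamma\neq\delta$, the points of $X$ with $y_\gamma y_\delta\neq0$ lie over at most one of the clopen sets $\{(\alpha,\beta)\}\times C$, so they do not accumulate over $*$. Hence $X$ is compact, and clearly it has weight $\aleph_2$.

The fibre of $X\to\Omega$ over $(\alpha,\beta,c)$ is a union of two segments, and the fibre over $*$ is an inverse limit of finite wedges of segments. By \ref{D:lim} and \ref{D:fib}, $\dim X=1$. By \ref{D:ext}, $X$ has property $\Pall$.

Suppose that $X=M(K)$. For each $\gamma\in\Lambda$, choose $a_\gamma\in\Hol(K)$ with $|\hat a_\gamma-(2y_\gamma-1)|<1$. For $s\in I$, let $u_\gamma(s)$ be the value of $\hat a_\gamma$ at the point over $*$ having $y_\gamma=s$ and all other coordinates zero. Then $u_\gamma(0)<0<u_\gamma(1)$. Let $s_\gamma<1$ be the largest zero of $u_\gamma$.

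The coordinates $y_\delta$, together with the continuous functions on $\Omega$ supported on a single set $\{(\alpha,\beta)\}\times C$, separate the points of $X$. By the Stone--Weierstrass theorem, $\hat a_\gamma$ is a uniform limit of polynomials in countably many of these functions. Let $S_\gamma\subseteq\Lambda$ be the countable set of all the indices $\delta,\alpha,\beta$ that occur in them. By cardinality, we can choose
\[
\beta\in\Lambda_2\setminus\bigcup_{\gamma\in\Lambda_1}S_\gamma,\qquad\text{and then}\qquad\alpha\in\Lambda_1\setminus S_\beta.
\]
Let $\xi=((\alpha,\beta,c),y)\in X$. Since $\beta\notin S_\alpha$, none of the functions used for $\hat a_\alpha$ distinguishes $\xi$ from the point over $*$ that has the same coordinate $y_\alpha$ and all other coordinates zero. The same applies with $\alpha$ and $\beta$ exchanged. Therefore
\[
\xi(a_\alpha)=u_\alpha(y_\alpha),\qquad \xi(a_\beta)=u_\beta(y_\beta).
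\]

Choose $c$ with $h_1(c)=s_\alpha$ and $h_2(c)=s_\beta$, and consider the fibre over $(\alpha,\beta,c)$. At its points with $y_\alpha>s_\alpha$ and $y_\beta=s_\beta$, we have $\xi(a_\beta/a_\alpha)=0$. At its points with $y_\alpha=s_\alpha$ and $y_\beta>s_\beta$, we have $\xi(a_\beta/a_\alpha)=\infty$. Both sets accumulate at the point with $(y_\alpha,y_\beta)=(s_\alpha,s_\beta)$. This contradicts the continuity of $\xi\mapsto\xi(a_\beta/a_\alpha)$.
\end{proof}

We do not know whether Theorem \ref{thm:main}, \ref{main:P} $\Longrightarrow$ \ref{main:real}, holds for compact spaces of weight $\aleph_1$.

\section{Rational function fields}\label{sect:rational}
We end by showing that, in spite of Corollary \ref{cor:H2}, realizable spaces of every finite dimension exist. A formally real field is \emph{totally Archimedean} if all its orderings are Archimedean. In this case every $\R$-place is an embedding in $\R$, and the space of $\R$-places is zero-dimensional \cite[Section 1]{bkkmp}. The following statement is \cite[Conjecture 1.2]{bkkmp}.

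\begin{theorem}\label{thm:dimension}
Let $k$ be a subfield of $\R$, let $n\geq1$ and let $F:=k(t_1,\ldots,t_n)$. Then $\dim M(F)\geq n$, and equality holds if $k$ is totally Archimedean.
\end{theorem}
\begin{proof}
Consider the smooth projective $k$-varieties $V$ equipped with a birational morphism $V\to\PP^n$, up to isomorphism over $\PP^n$. By Hironaka's theorem they form a directed system that satisfies the hypothesis of Lemma \ref{lemma:limit}. So $M_k(F)\simeq\varprojlim V(\R)$, and $\dim M_k(F)\leq n$ by \ref{D:lim}.

Each map $V(\R)\to\RP^n$ is a diffeomorphism over a nonempty open set, so it has degree $1$ modulo $2$. Hence the generator of $H^n(\RP^n;\Z/2)$ has nonzero pullback to every $V(\R)$, and therefore to the limit. By \ref{D:ext}, $\dim M_k(F)=n$. Since $M_k(F)$ is closed in $M(F)$, we get $\dim M(F)\geq n$.

Suppose that $k$ is totally Archimedean. The fibre of the restriction map $M(F)\to M(k)$ over an embedding $\iota\colon k\to\R$ is homeomorphic to $M_{\iota(k)}(\iota(k)(t_1,\ldots,t_n))$, which has dimension $n$ by the first part of the proof. By \ref{D:fib}, $\dim M(F)\leq n$.
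\end{proof}

\end{document}
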